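# Onsager–Machlup Fluctuations and Long Range Correlations in Steady States of Interacting Quantum Chains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider boundary driven spin-½ chains with a finite range, number conserving Hamiltonian and dephasing, both of arbitrary strength. The dephased XXZ chain is an example. For reservoir densities whose difference is below a threshold independent of the length of the chain, we prove from the Lindblad equation that, in the steady state, (a) the quantum density fluctuations converge to a classical Onsager–Machlup process, (b) their spatial correlations are of long range whenever the two densities differ, and (c) the von Neumann entropy differs from its local equilibrium value by an explicit finite amount. No regression, chaoticity or local equilibrium hypothesis is made.

## 1. Introduction

Fluctuating hydrodynamics makes two predictions about a diffusive system held in a steady state by reservoirs. Its density fluctuations should form a Gaussian Markov process of Onsager–Machlup type [14], and they should be correlated across the whole sample [19]. Sewell [16, 17] obtained both statements for quantum systems from four hypotheses: the existence of a classical Markov limit, a regression law, chaoticity of the currents, and local equilibrium. This leaves the question of whether an interacting quantum dynamics really behaves in that way.

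Microscopic answers have so far relied on special structure. The dephased XX chain [23] and the quantum exclusion process [3] can be solved because their correlation functions obey closed equations. The same is true of the classical symmetric exclusion process [19, 11]. For the dephased XXZ chain, long range correlations have been observed numerically [22]. Entropy methods give the time dependent fluctuations of classical gradient systems on a torus [10, 13], but Ref. [13] lists even the classical non-gradient case as open. A general interacting quantum chain is non-gradient, and dephasing noise does not by itself transport anything.

In this article we treat such chains and prove that, in the steady state,

(a) all time ordered moments of the density fluctuation field converge to those of the Onsager–Machlup process of Ref. [16];

(b) the spatial correlations are of long range for *every* chain of the class, not merely for generic ones; and

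(c) the von Neumann entropy obeys the formula that Derrida, Lebowitz and Speer [6] proposed for classical lattice gases (see [4] for the exclusion process).

The interaction and the dephasing rate are arbitrary and fixed. The difference of the reservoir densities is also fixed, but it has to be sufficiently small. To our knowledge, none of (a)–(c) was previously known for the dephased XXZ chain.

We expand the state in excitations above a product state. A local similarity transformation, in the spirit of hypocoercivity [21], makes the generator elliptic (Section 3). We then show that the correctors of the non-gradient method [20, 15] decay quickly (Section 4). Here we borrow the compactness method of Avellaneda and Lin [2] and two-scale convergence [1]. Degree expansions were used for transport coefficients in [12], and quantitative homogenisation of classical exclusion processes is developed in [7, 9]. The main step is an operator version of the corrected local equilibrium state of [8], which gives resolvent bounds uniform in the length of the chain (Section 5). Sections 6 and 7 identify the limit.

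## 2. The Model

*The Quantum Picture.* Each site $z=1,\dots,N$ carries a copy of $\mathbb C^2$, with raising and lowering operators $S_z^\pm$ and occupation number $n_z=S_z^+S_z^-$. The Hamiltonian is $H_N=\sum_{X\subset[1,N]}H_X$. The interaction $\{H_X\}$ is translation invariant and of finite range, and each $H_X$ commutes with $\sum n_z$. We make one further assumption.

*(A) The matrix element of $H_N$ between two occupation number states that differ by a nearest neighbour hop is never zero.*

This holds for the XXZ Hamiltonian $\sum_z(S_z^+S_{z+1}^-+S_z^-S_{z+1}^++\Delta n_zn_{z+1})$, and it survives the addition of longer hops or of any diagonal interaction. The density matrix evolves with the generator

$$\mathbb L\omega=-i[H_N,\omega]-\gamma\sum_z(1-E_z)\omega+\mathcal R_{1,\rho_-}\omega+\mathcal R_{N,\rho_+}\omega.\tag{1}$$

Here $E_z\omega=n_z\omega n_z+(1-n_z)\omega(1-n_z)$, and the reservoirs are described by

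$$\mathcal R_{z,\rho}\omega=\kappa\rho\bigl(S_z^+\omega S_z^--\tfrac12\{1-n_z,\omega\}\bigr)+\kappa(1-\rho)\bigl(S_z^-\omega S_z^+-\tfrac12\{n_z,\omega\}\bigr).$$

The rates $\gamma,\kappa$ are positive, $\rho_\pm\in(0,1)$, and we put $\delta=|\rho_+-\rho_-|$.

*The Hydrodynamical Picture.* Let $D(\rho)$ be a smooth positive diffusion coefficient, and put $\chi=\rho(1-\rho)$ and $\sigma=D\chi$. The steady profile $\bar\rho$ solves

$$(D(\bar\rho)\bar\rho')'=0,\qquad\bar\rho(0)=\rho_-,\quad\bar\rho(1)=\rho_+.\tag{2}$$

Functions of $\rho$ are regarded as functions on $[0,1]$ by evaluation at $\bar\rho$. A prime denotes the derivative in position, a dot the derivative in $\rho$, and a subscript $z$ the value at $z/N$. In particular $\rho_z=\bar\rho(z/N)$.

The linearised hydrodynamical operator is $\mathcal Lv=(Dv)''$, with Dirichlet conditions. For a test function $G$ we write $G^t=e^{t\mathcal L^*}G$. The Onsager–Machlup process is the stationary solution of

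$$\partial_t\xi_t=\mathcal L\xi_t+\bigl(\sqrt{2\sigma}\,\mathsf w_t\bigr)',\tag{3}$$

where $\mathsf w$ is space-time white noise.

For $\lambda\ge0$, the operator $\lambda-\sum_i\mathcal L_i$ on $(0,1)^n$ is an isomorphism from $H_0^1$ to $H^{-1}$, as one sees by pairing its action on $v$ with $D^{\otimes n}v$. We may therefore define $\Gamma\in H^1_0((0,1)^2)$ by

$$(\mathcal L_1+\mathcal L_2)\Gamma=-\Phi(x_1)\,\delta_{\rm Dirac}(x_1-x_2),\qquad\Phi=\sigma(\bar\rho)''.\tag{4}$$

Put $\Sigma(G)=\int\chi G^2+\Gamma(G,G)$. Integration by parts gives $-\frac d{dt}\Sigma(G^t)=2\int\sigma\,|(G^t)'|^2$. Thus $\Sigma(G)$ is the variance of $\xi_t(G)$, and

$$\mathbf E\bigl(e^{\xi_t(G)}\mid\xi_s,\ s\le0\bigr)=\exp\bigl(\xi_0(G^t)+\tfrac12\Sigma(G)-\tfrac12\Sigma(G^t)\bigr).\tag{5}$$

*Relationship between the Two Pictures.* For smooth $G$, let $\xi^N(G)=N^{-1/2}\sum_zG_z(n_z-\rho_z)$. Let $\Xi(G)$ denote multiplication of a matrix by $\xi^N(G)$, on the left or on the right. The side may be chosen separately at each occurrence.

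**Theorem.** *Assume (A). There is a real analytic function $D$ on $(0,1)$, bounded above and below by positive constants, with the following property. For each $\rho_-$ there are $\delta_0,c>0$ such that, for $\delta\le\delta_0$ and all large $N$, the generator (1) has a unique steady state $\omega_N$, and its nonzero eigenvalues have real parts at most $-cN^{-2}$. Moreover, the following hold as $N\to\infty$.*

*(a) For $t_1\le\dots\le t_m$ and $G^{(1)},\dots,G^{(m)}\in C^\infty[0,1]$,*

$$\operatorname{tr}\Bigl[\Xi(G^{(m)})e^{N^2(t_m-t_{m-1})\mathbb L}\cdots e^{N^2(t_2-t_1)\mathbb L}\,\Xi(G^{(1)})\,\omega_N\Bigr]\longrightarrow\mathbf E\prod_{i=1}^m\xi_{t_i}(G^{(i)}).\tag{6}$$

*(b) The truncated correlation $N(\langle n_yn_z\rangle-\langle n_y\rangle\langle n_z\rangle)1_{y\ne z}$, regarded as a step function of $(y/N,z/N)$, converges in $L^2$ to $\Gamma$. If $\rho_+\ne\rho_-$, then $\Gamma\ne0$.*

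*(c) Let $S$ be the von Neumann entropy, $\mathsf s(\rho)=-\rho\ln\rho-(1-\rho)\ln(1-\rho)$, and $\det_2$ the regularised Fredholm determinant. Then*

$$S(\omega_N)-\sum_z\mathsf s(\langle n_z\rangle)\longrightarrow\tfrac12\ln{\det}_2\bigl(1+\chi^{-1/2}\Gamma\chi^{-1/2}\bigr).\tag{7}$$

**Comments.** (1) Eq. (6) is the classical limit postulated in Eq. (4) of Ref. [16], for the operator orderings that a Lindblad equation defines. The limit obeys the regression law of that paper, and its noise has the covariance derived there from chaoticity and local equilibrium.

(2) The case $m=1$ shows that the field may equally be centred on its exact mean.

(3) The function $\Phi$ is the one in Sewell's criterion for long range correlations. Its non-vanishing will follow from the analyticity of $D$.

## 3. The Generator in Elliptic Form

*Frames.* Let $\nu_\rho$ be the diagonal one-site state of density $\rho$. We identify $2\times2$ matrices with vectors of $\mathbb C^4$, with basis $e_0,\dots,e_3$, by the map

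$$\Theta_\rho\omega=\bigl(\operatorname{tr}\omega,\ \chi^{-1/2}\operatorname{tr}\omega(n-\rho),\ \chi^{-1/4}\omega_{01},\ \chi^{-1/4}\omega_{10}\bigr),$$

which we call the *frame* $\rho$. Then $\Theta_\rho\nu_\rho=e_0$, and $\|\Theta_\rho\omega\|$ is the Hilbert–Schmidt norm of $\nu_\rho^{-1/4}\omega\nu_\rho^{-1/4}$. With $b^*=|e_1\rangle\langle e_0|$ and $\varpi=\operatorname{diag}(0,1,\frac12,\frac12)$, we have

$$\Theta_\rho\mathcal R_\rho\Theta_\rho^{-1}=-\kappa\varpi,\qquad-\dot\Theta_\rho\Theta_\rho^{-1}=X:=\chi^{-1/2}b^*+\frac{\dot\chi}{2\chi}\,\varpi.\tag{8}$$

We call a superoperator *conservative* if it commutes with left and with right multiplication by $\sum n_z$. If the same frame is used at every site, a conservative superoperator is unitarily equivalent to its Hilbert–Schmidt version.

*Excitations.* The product basis is labelled by *configurations* $s=(s_z)$, with $s_z\in\{0,1,2,3\}$. The sites with $s_z\neq0$ are *excitations*, and their number is the *degree*. A configuration is *classical* if all $s_z\le1$, and it is then identified with its set of excitations. A vector is *supported in* an interval $B$ if all its excitations lie in $B$. We use the following notation.

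- $\Omega=\otimes e_0$, $\ m_z=1-|e_0\rangle\langle e_0|_z$, $\ \mathcal N=\sum m_z$, $\ \Pi_B=\prod_{z\in B}(1-m_z)$ and $\mathbf 1=\sum b_z^*\Omega$.
- $E_B=\prod_{z\in B}E_z$ projects on the configurations that are classical in $B$, and $E$ is the product over all sites.
- $\pi_z$ exchanges the sites $z$ and $z+1$.
- $P_B$ is $E_B$ times the symmetriser of the sites of $B$, and $Q_B=1-P_B\le1-\Pi_B$.

In terms of matrices, $P_B$ projects on the functions of $\sum_Bn_z$. It has the same form in every uniform frame, and it commutes with $\mathcal N$, $\sum b_z$, $\sum b_z^*$ and $\sum\varpi_z$.

Fix an integer $r$ that is large compared with the range of the interaction. Put $I_x=[x,x+r]$, $Q_x=Q_{I_x}$ and $\Pi_x=\Pi_{I_x}$, and define

$$\mathcal E(f)=\sum_{x=1}^{N-r}\|Q_xf\|^2+\|m_1f\|^2+\|m_Nf\|^2.$$

Non-negative matrices with the same kernel are comparable. Hence $\mathcal E$ is comparable with $\sum\|(1-\pi_z)f\|^2+\mathcal E_d(f)$, where

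$$\mathcal E_d(f)=\sum_z\|(1-E_z)f\|^2+\|m_1f\|^2+\|m_Nf\|^2.$$

The dissipative part of $\mathbb L$ controls only $\mathcal E_d$. The next lemma recovers the rest.

**Lemma 1.** *There is an invertible superoperator $W$, independent of $\rho_\pm$, such that $EW=E$ and*

$$-W\mathbb LW^{-1}=\sum_{x=1}^{N-r}a_x+a_-+a_+.$$

*The $a_x$ are the translates of a conservative superoperator $a=Q_0aQ_0$ acting in $I_0$. The terms $a_\pm$ act in the end intervals $I_\pm$ of $r+1$ sites, and $a_\pm=(1-\Pi_{I_\pm})a_\pm(1-\Pi_{I_\pm})$ in the frame $\rho_\pm$. If $\rho_+=\rho_-=\rho$, then in the frame $\rho$*

$$-\operatorname{Re}\langle f,W\mathbb LW^{-1}f\rangle\ge c\,\mathcal E(f),\tag{9}$$

*with $c>0$ independent of $N$ and $\rho$.*

**Proof.** Let $H^{(x)}$ consist of the matrix elements of $H_N$ for a hop across the bond $(x,x+1)$. It acts in $J_x=[x-r_0,x+1+r_0]\cap[1,N]$, where $r_0$ is the range of the interaction. Put

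$$Z_x\omega=i[H^{(x)},E_{J_x}\omega].$$

This is conservative, and its range is off-diagonal at both $x$ and $x+1$. Hence $EZ_x=0$, and $Z_xZ_y=0$ for $|x-y|\le r_0+1$. For larger separations $Z_x$ and $Z_y$ commute, because they act on their common sites only through the projections on diagonal matrix units. We set

$$W=\prod_x(1+\varepsilon Z_x)=\exp\Bigl(\varepsilon\sum_xZ_x\Bigr).$$

Conjugation by $W$ enlarges supports by a bounded amount. Every $Z_x$, and every bulk term of $\mathbb L$, is annihilated on both sides by $P_J$ if it acts in the interval $J$. The reservoir terms are annihilated on both sides by $\Pi_J$. This proves the structural statements.

We expand the left side of (9) in $\varepsilon$. The term of order zero is at least $c\mathcal E_d$. The remainder after first order is at most $C\varepsilon^2\mathcal E$ in modulus.

At first order, the commutator of $Z_x$ with the bulk generator acts in a bounded interval $J$. Its blocks containing a factor $1-E_J$ contribute at most $C\|(1-E_J)f\|\,\|Q_Jf\|$. Since $E_JZ_x=0$, the remaining block contributes, in Hilbert–Schmidt terms,

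$$\bigl\langle[H_{(J)},E_Jf],[H^{(x)},E_Jf]\bigr\rangle=\sum_{\eta}|H^{(x)}_{\eta,\pi_x\eta}|^2\,\|f_{\eta\eta}-f_{\pi_x\eta,\pi_x\eta}\|^2.$$

Here $H_{(J)}=\sum_{X\subset J}H_X$, and $\eta$ runs over the occupation number states of $J$. By (A) this is at least $c\|(1-\pi_x)E_Jf\|^2$. The commutators with the reservoir terms contribute at most $C(\mathcal E_d\mathcal E)^{1/2}$. The total is therefore at least

$$c\mathcal E_d+c\varepsilon\mathcal E-C\varepsilon(\mathcal E_d\mathcal E)^{1/2}-C\varepsilon^2\mathcal E,$$

and (9) follows on fixing $\varepsilon$ small. ∎

From now on $a=a(\rho)$ denotes the bulk term in the frame $\rho$. It is analytic in $\rho$, and its norm is independent of $\rho$.

## 4. The Correctors and the Diffusion Coefficient

*Invariant Functions.* In this section the sites range over $\mathbb Z$. We work with functions on the nonempty configurations of finite degree, and local operators act on them pointwise. Let $\tau_y$ be translation by $y$, with $\tau=\tau_1$. Let $\min s$ be the position of the leftmost excitation of $s$, and $d(s)$ the distance between its extreme excitations.

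For a translation invariant function $F$, put

$$\|F\|_R^2=\sum_{\min s=0,\ R\le d(s)\le4R}|F(s)|^2,$$

$$\mathcal E(F,R)=\sum_{d(s)\ge R}\Bigl(|(1-\pi_0)F(s)|^2+|(1-E_0)F(s)|^2\Bigr).$$

Up to constants and a shift of $R$ by $4r$, the second quantity is $\|1_{d\ge R}Q_0F\|^2$.

Let $F_n$ be the restriction of $F$ to the classical configurations of degree $n$, and $F_{\rm nc}$ its restriction to the non-classical ones. The map $(z_1<\dots<z_n)\mapsto(z_i-i)_i$, followed by symmetric extension, turns $F_n$ into a symmetric function on $\mathbb Z^n$. Its energy becomes the ordinary lattice Dirichlet form. For fixed $n$ we may therefore use the usual Poincaré and Rellich theorems. For large $R$ they give the first of the bounds

$$\inf_{c}\|F_n-c\|_R^2\le C_nR^2\mathcal E(F_n,R),\qquad\|F_{\rm nc}\|_R^2\le\mathcal E(F,R),\tag{10}$$

and the second is immediate.

Let $\mathcal G$ be the closure in $\ell^2$ of the vectors $Q_0\Psi$, where $\Psi$ is invariant and finitely supported modulo translations. Then

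$$F\text{ invariant and }Q_0F\in\ell^2\quad\Longrightarrow\quad Q_0F\in\mathcal G.\tag{11}$$

To see this, work in one degree, subtract the constant in (10), and cut off linearly between $d=2R$ and $d=3R$. By (10) the error tends to zero. Conversely, every element of $\mathcal G$ is of the form $Q_0F$ with $F$ invariant, since the graph of each classical sector is connected.

In high degree we need a Hardy inequality. If $n\ge5$ and $Q_0F\in\mathcal G$, then for a suitable choice of the additive constant in $F_n$,

$$\|F_n\|_R^2\le Cn^{-1}R^2\,\mathcal E(F_n,R),\tag{12}$$

with $C$ independent of $n$ and $R$.

It suffices to prove (12) for finite support. Let $u_d$ be the norm, modulo translations, of $F_n$ on the configurations of diameter $d\ge n-1$. Such a configuration has gaps $g_1,\dots,g_{n-1}$ with sum $d$. Enlarge the $i$-th gap with probability $g_i/d$, by moving the excitations to its right one step each, starting with the last. Every configuration of diameter $d+1$ then receives total weight $1-(n-2)/d$. The paths have fewer than $n$ steps, and each step determines the starting configuration. Hence

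$$u_d\le\bigl(1-(n-2)/d\bigr)^{1/2}u_{d+1}+(n\eta_d)^{1/2},$$

where $\eta_d$ is the energy of the edges used. Iterating, and applying the Schwarz inequality, we obtain

$$u_d\le\sum_{d'\ge d}(d/d')^{(n-2)/2}(n\eta_{d'})^{1/2},\qquad u_d^2\le Cd\sum_{d'\ge d}(d/d')^{(n-2)/2}\eta_{d'}.$$

Summation over $R\le d\le4R$ gives (12).

*The Cell Problem.* Put $\ell=\sum_zz\,b_z^*\Omega$ and $w=Q_0\ell$. Let $g$ be smooth with compact support, and let $\phi$ be finitely supported. Apply (9), far from the ends of a long chain, to

$$\sum_z\bigl[g(z/R)b_z^*\Omega+R^{-1}g'(z/R)\tau_z\phi\bigr],$$

and let $R\to\infty$. This gives $\operatorname{Re}\langle v,av\rangle\ge c\|v\|^2$ on $\mathbb Cw\oplus\mathcal G$. By the Lax–Milgram theorem, there is a unique *corrector* $\psi\in\mathcal G$ such that

$$j:=a(w+\psi)\perp\mathcal G.\tag{13}$$

Equivalently, $\sum_x\tau_xj=0$ pointwise. We denote by $\psi^*,j^*,\dots$ the corresponding objects for $a^*$, and define

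$$D=\langle w,j\rangle=\langle j^*,w\rangle=\langle w+\psi,j\rangle=\langle w+\psi^*,j\rangle.\tag{14}$$

This number is real, because $a$ preserves Hermiticity of matrices. It is analytic in $\rho$, and it lies between two positive constants on all of $(0,1)$.

**Proposition 1.** *Let $\rho$ range over a compact subinterval of $(0,1)$. Then $\psi=Q_0F$, where $F$ is invariant and has no component of degree one, and for some $\alpha>0$*

$$\|e^{\alpha\mathcal N}\partial_\rho^iF\|_R\le CR^{-7/4}\qquad(0\le i\le3,\ R\ge1).\tag{15}$$

*The same holds for $\psi^*=Q_0F^*$.*

**Proof.** Write $\psi=Q_0F$, with $F_1=0$ and with $F_n$ normalised as in (12) for $n\ge5$. Since $a$ is conservative, $\psi$ is invariant under the rotation that multiplies $e_2$ and $e_3$ by opposite phases. So $F$ has no component of degree one. We abbreviate $\mathcal E(F,R)$ to $\mathcal E(R)$.

*Step 1: a Caccioppoli inequality.* Let $\tilde F$ be $F$ minus constants in finitely many classical sectors. Let $\zeta(d)$ increase linearly from $0$ at $2R$ to $1$ at $3R$. Let $\bar\zeta(s)$ be the value of $\zeta$ at the diameter of the union of $I_0$ with the excitations of $s$. Then $\bar\zeta$ commutes with $Q_0$ and $a$.

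On configurations that meet $I_0$, the difference $\zeta-\bar\zeta$ is $O(1/R)$. It vanishes unless an extreme excitation lies in $I_0$ and $d$ is within $2r$ of $[2R,3R]$. With $\epsilon=R^{-1}\|\tilde F\|_R$, it follows that

$$Q_0(\zeta\tilde F)=\bar\zeta\psi+O(\epsilon),\qquad Q_0(\zeta^2\tilde F)=\bar\zeta\bigl(Q_0(\zeta\tilde F)+O(\epsilon)\bigr)+Q_0\bigl((\zeta-\bar\zeta)^2\tilde F\bigr).$$

The pairing of the last term with $a\psi=a\tilde F$ is $O(\epsilon^2)$. By (11) and (13), $Q_0(\zeta^2\tilde F)$ is orthogonal to $a\psi$ for large $R$. Coercivity now gives $\|Q_0(\zeta\tilde F)\|\le C\epsilon$. By (10) and (12), we can therefore fix $n_0$ so that, for large $R$,

$$\mathcal E(4R)\le4^{-6}\mathcal E(R)+CR^{-2}\sum_{n=2}^{n_0}\inf_c\|F_n-c\|_R^2.\tag{16}$$

*Step 2: blow-up.* Take a sequence along which $R\to\infty$, $\rho$ converges and $\mathcal E(R)>0$. Put $f=F/\mathcal E(R)^{1/2}$ and fix $n\ge2$.

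Consider the functions $U_R(z/R)=R^{(n-3)/2}f_n(z)$ on the exterior domain $\{d>1\}$ of $\mathbb R^n/\mathbb R(1,\dots,1)$. Their discrete gradients are bounded in $L^2$. Along a subsequence, and modulo constants, they converge in $L^2_{\rm loc}$ to a symmetric function $U$. The gradients converge weakly, and $\int|\nabla U|^2\le C_n$. We claim that

$$\int\partial_1g\,\partial_1U=0\tag{17}$$

for every real, smooth, symmetric $g$ on this quotient that is constant near $\{d\le1\}$ and vanishes for large $d$.

Let $\Psi=\sum_y\tau_y\phi$, with $\phi$ finitely supported. We test (13) with $Q_0\Upsilon$, where

$$\Upsilon=\sum_{z\in\mathbb Z^n}b^*_{z_2}\cdots b^*_{z_n}\Bigl[g(z/R)\,b^*_{z_1}\Omega+\frac nR\,\partial_1g(z/R)\,\tau_{z_1}\phi\Bigr].$$

Write $z'=(z_2,\dots,z_n)$ and $u(z')=\partial_1g(0,z'/R)$. Let $\sum'$ run over distinct points outside $[-\sqrt R,\sqrt R]$. Then, in $\ell^2$,

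$$Q_0\Upsilon=\frac nR\sum\nolimits'u(z')\,b^*_{z_2}\cdots b^*_{z_n}(w+Q_0\Psi)+o(R^{(n-3)/2}).$$

Indeed, by Taylor's formula the error is $O(R^{-2})$ on $O(R^{n-1})$ configurations and $O(R^{-1})$ on $O(R^{n-3/2})$ others. All the configurations involved have $d>R+4r$.

For fixed $s$ and large $R$, define

$$Y_R(s)=R^{(1-n)/2}\sum\nolimits'u(z')f(s\cup z').$$

By the Schwarz inequality, $Q_0Y_R$ has a pointwise subsequential limit $\beta\in\ell^2$. With $a$ taken at the limiting density, Eq. (13) yields

$$\langle w+Q_0\Psi,a\beta\rangle=0\quad\text{for all }\Psi.\tag{18}$$

Since $f$ is invariant and $u$ varies slowly, we also have $Q_xY_R\to\tau_x\beta$ for every $x$. So, modulo a constant in each classical sector, $Y_R$ converges pointwise to a function $Y$ with $Q_xY=\tau_x\beta$. The function $\tau Y-Y$ then vanishes on non-classical configurations and is constant on each classical sector.

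In degree $m\ge2$ this constant is a sum of $m$ edge increments of $Y$. These tend to zero as the excitations separate, because $\beta\in\ell^2$. So the constant is zero. In degree one, $Y$ is affine with slope

$$c=\lim\bigl[Y_R(\{1\})-Y_R(\{0\})\bigr]=\int\partial_1g\,\partial_1U.$$

By (11), $\beta\in cw+\mathcal G$. Letting $Q_0\Psi\to\psi^*$ in (18) gives $cD=0$, which proves (17).

*Step 3: decay.* By (17) and symmetry, $U$ is harmonic in an exterior domain of $\mathbb R^{n-1}$, with finite energy and zero flux. If $n=2$, it is constant.

If $n\ge3$, we expand $U$ in spherical harmonics. There is no monopole, since the flux vanishes. There is no dipole or quadrupole, since the permutation group acts irreducibly on $\mathbb R^{n-1}$ and so has no invariant harmonic polynomial of degree one or two. Thus $U=\mathrm{const}+O(d^{-n})$, and for $L\ge4$

$$L^{-2}\inf_c\int_{L\le d\le4L}|U-c|^2\le C_nL^{-n-3}\le C_nL^{-6}.$$

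By (16), the numbers $t_k=\limsup\mathcal E(4^kR)/\mathcal E(R)$ satisfy $t_1\le1$ and $t_{k+1}\le4^{-6}t_k+C4^{-6k}$. Hence $t_k\le Ck4^{-6k}$, with $C$ independent of the sequence. Given $\theta>0$, there is consequently a $k$ such that $\mathcal E(4^kR)\le4^{-(6-\theta)k}\mathcal E(R)$ for all large $R$ and all $\rho$ in the interval. Therefore

$$\mathcal E(R)\le C_\theta R^{-6+\theta}.\tag{19}$$

*Step 4: weights and derivatives.* As in the method of Combes and Thomas [5], the operator $e^{\alpha\mathcal N}ae^{-\alpha\mathcal N}=a+O(\alpha)$ is still coercive for small $\alpha$. Solving the conjugated cell problem shows that $e^{\alpha\mathcal N}\psi$ is an analytic $\ell^2$-valued function of $\rho$.

We interpolate this with (19), using the Landau–Kolmogorov inequality in $\rho$ and Hölder's inequality in the weight. After decreasing $\alpha$, we obtain $\|1_{d\ge R}\,e^{\alpha\mathcal N}\partial_\rho^i\psi\|^2\le CR^{-11/2}$ for $i\le3$.

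The bound (15) now follows from (10) and (12). For $n=2,3,4$, the means of $F_n$ over overlapping shells of radii $R$ and $2R$ differ by $O(R^{-7/4-(n-1)/2})$, and we normalise $F_n$ so that they tend to zero. The whole proof applies equally to $a^*$. ∎

*Two Consequences.* Let $A=\sum_{x\in\mathbb Z}a_x$. We note that $\|\sum_xO_xv\|\le C\|\mathcal Nv\|$ if each $O_x=(1-\Pi_x)O_x(1-\Pi_x)$ acts in $I_x$ and has norm at most one. This follows from the Schwarz inequality, degree by degree. Powers of $\mathcal N$ will be absorbed by decreasing $\alpha$.

**Lemma 2.** *Put $B_{-1}=I_0$ and $v_{-1}=aw$. For $k\ge0$ there are increasing integers $d_k\asymp2^k$, independent of $\rho$, intervals $B_k=[-2r,d_k+2r]$, and vectors $\phi_k,h_k,v_k$ such that $F=\sum_{y,k}\tau_y\phi_k$ and*

$$A\phi_k=v_k-v_{k-1}+(1-\tau)h_k.\tag{20}$$

*They have the following properties.*

*(i) $\phi_k$ is supported in $[0,d_k]$ and has an excitation at $0$. The vector $h_k$ is supported in $[-r,d_k+r]$ and has an excitation in $[-r,r]$. The vector $v_k$ is supported in $B_k$, and $P_{B_k}v_k=0$.*

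*(ii) With the weight $e^{\alpha\mathcal N}$, and with up to two derivatives in $\rho$,*

$$\|\phi_k\|+\|h_k\|\le C2^{-7k/4},\qquad\|v_k\|\le C2^{-9k/4}.\tag{21}$$

*(iii) Of the vectors with $k\ge0$, only $h_0$ has a component of degree one, and $\langle\mathbf 1,h_0\rangle=-D$.*

*The same statements hold for $a^*$.*

**Proof.** Put $\phi=1_{\min s=0}F$ and $v=aw+A\phi$. Then $v$ vanishes unless $|\min s|\le r$, and $\sum_y\tau_yv=0$ by (13). Hence $h=\sum_{y\ge0}\tau_yv$ also vanishes unless $|\min s|\le r$, and $v=(1-\tau)h$.

By (15), the Sobolev embedding in $\rho$ and the pigeonhole principle, we can choose $d_k\in[8r2^k,12r2^k]$ so that the part of $\phi$ with $|d-d_k|\le2r$ has norm $O(2^{-9k/4})$ in the sense of (ii).

Let $\phi_k$ and $h_k$ be the parts of $\phi$ and $h$ with $d_{k-1}<d\le d_k$, where $d_{-1}=-1$. Then (20) holds with

$$v_k=A(1_{d\le d_k}\phi)-1_{d\le d_k}A\phi.$$

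This involves only diameters within $2r$ of $d_k$, which gives (21). The identity $P_{B_k}v_k=0$ follows inductively from (20), since $\tau h_k$ is obtained from $h_k$ by a permutation of $B_k$. Finally, $D=\langle\ell,v\rangle=\langle\ell,(1-\tau)h\rangle=-\langle\mathbf 1,h\rangle$. ∎

**Lemma 3.** *With $b^*$ summed over all sites, $\langle j^*,b^*w\rangle=\sqrt\chi\,\dot D$.*

**Proof.** Let $X$ also be summed over all sites. By (8), $\dot a=aX-Xa$. So (13) and (14) give

$$\dot D=\langle w+\psi^*,\dot a(w+\psi)\rangle=\langle X^*j^*,w+\psi\rangle-\langle X^*(w+\psi^*),j\rangle.$$

The vectors $X^*j^*$ and $X^*\psi^*$ are in $\ell^2$ by (15), because $\|bv\|\le|B|^{1/2}\|\mathcal N^{1/2}v\|$ for $v$ supported in $B$.

The operator $X^*$ commutes with $Q_0$ and with translations, and the sums involved converge absolutely by (15). Hence $\sum_x\tau_xX^*j^*=0$, that is, $X^*j^*\perp\mathcal G$. Also $X^*\psi^*=Q_0X^*F^*\in\mathcal G$, by (11). Thus

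$$\dot D=\langle j^*,Xw\rangle-\langle X^*w,j\rangle.$$

Since $bw=0$ and $\varpi w=w$, the result follows from (8) and (14). ∎

## 5. Stability of the Steady State

We return to the finite chain and use the position dependent frame $\Theta=\otimes_z\Theta_{\rho_z}$. Constants are now independent of $N$ and of small $\delta$. Put

$$M=-N^2\Theta W\mathbb LW^{-1}\Theta^{-1}=\sum_xM_x+M_-+M_+.$$

Here $M_x=N^2T_x^{-1}a_xT_x$, where $a_x$ is taken in the frame $\rho_x$ and

$$T_x=\bigotimes_{z\in I_x}\Theta_{\rho_x}\Theta_{\rho_z}^{-1}=1+N^{-1}\bar\rho_x'\sum_{z\in I_x}(z-x)X_z+O(\delta N^{-2}).\tag{22}$$

The first coordinate of every frame is the trace. Therefore $\Pi_xT_x=\Pi_x$, $\ \Pi_xM_x=0$, and the range of $M$ lies in $\Omega^\perp$.

Let $M_0=N^2(\sum a_x+a_-+a_+)$, with $a_\pm$ in the frames $\rho_\pm$. It differs by a form of order $\delta N^2\mathcal E$ from its equilibrium version. So by (9), $\operatorname{Re}\langle f,M_0f\rangle\ge cN^2\mathcal E(f)$ for small $\delta$.

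Put $\|f\|_1^2=\|f\|^2+N^2\mathcal E(f)$. The *size* of an operator is its norm as a sesquilinear form with respect to $\|\cdot\|_1$. We call an operator *admissible* if, for some fixed $\alpha>0$, its component that changes the degree by $l$ has size at most $C\delta e^{-\alpha|l|}$.

The operator $M-M_0$ creates excitations from the vacuum, and its size can be of order $\delta\sqrt N$. We remove this term as follows. For a vector $v$ supported in $B$, let $[v]_B$ act as $|v\rangle\langle\Omega|$ in $B$ and as the identity elsewhere. It inserts $v$ if $B$ is empty and gives zero otherwise. With $p=\bar\rho'/\sqrt\chi$, define

$$K=N^{-1}\sum_{y,k}p_y\,[\tau_y\phi_k^y]_{y+B_k}.\tag{23}$$

The superscript $y$ means evaluation at $\rho_y$. The sum is over the $k\ge0$ and $y$ for which $y+B_k\subset[r+2,N-r-1]$.

**Proposition 2.** *The operator $M(1+K)-M_0$ is admissible. Moreover, for small $\alpha\ge0$,*

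$$\|e^{\alpha\mathcal N}Kf\|\le C\delta N^{-1/2}\|(1+\mathcal N)^{1/2}e^{\alpha\mathcal N}f\|.\tag{24}$$

**Proof.** Different degrees are orthogonal for $\|\cdot\|_1$, and the bounds (21) carry an exponential weight. We may therefore estimate one homogeneous component at a time, and ignore factors polynomial in the degree of an inserted vector.

*Step 1: elementary bounds.* We have

$$\|m_zf\|^2\le C\min(z,N+1-z)\,\mathcal E(f),\qquad\langle f,\mathcal Nf\rangle\le CN^2\mathcal E(f),\tag{25}$$

$$\sum_z\|m_zm_{z+d}f\|^2\le CnN\,\mathcal E(f)\qquad(d\ge1,\ f\text{ of degree }n),\tag{26}$$

$$\sum_y\|Q_{y+B}f\|^2\le C|B|^3\mathcal E(f).\tag{27}$$

The first follows by summing the inequality $\bigl|\|m_{z+1}f\|-\|m_zf\|\bigr|\le\|(1-\pi_z)f\|$ up to an end of the chain. For the second, apply the same argument to $m_zf$ on $[z+d,N]$ and sum over $z$. The third follows from the known fact that the nonzero eigenvalues of $\sum(1-\pi_z)$ on $(\mathbb C^2)^{\otimes B}$ are at least $c|B|^{-2}$ [15].

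Let $\|O_y\|\le1$ and $\|u_y\|\le1$. These bounds control four types of operator.

(I) The operator $N\sum_yQ_{y+B}O_y(1-\Pi_{y+B'})$ and its adjoint have size at most $C|B|^{3/2}|B'|^{1/2}$.

(II) The operator $\sum_y(1-\Pi_{y+B})O_y(1-\Pi_{y+B})$ has size at most $C|B|$.

(III) Suppose that $u_y$ has degree $l\ge2$, that its leftmost excitation is within $2r$ of $y$, and that $O_y$ changes the degree by at most $r+1$. Then $\sum_y[u_y]_{y+B}O_y$ has size at most $C(l|B|)^{1/2}$.

(IV) If $B$ is fixed, $u_y$ has degree one and $|\langle\mathbf 1,u_y\rangle|\le1/N$, then $\sum_y[u_y]_{y+B}$ has size at most $C$.

Statements (I) and (II) follow from the Schwarz inequality. For (III), note that $\|[u_y]^*g\|^2\le\sum\|m_zm_{z'}g\|^2$, where the sum is over the $O(|B|)$ possible pairs of extreme sites of $u_y$. By (26), $\sum_y\|[u_y]^*g\|\le C(n|B|)^{1/2}\|g\|_1$ for $g$ of degree $n$. The factor $n^{1/2}$ is transferred to $f$ and absorbed by (25). For (IV), write $u_y=Q_{y+B}u_y+O(1/N)$ and use (27).

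We shall treat in turn the terms of $M(1+K)=M+KM+[M,K]$.

*Step 2: the term $M$.* Write $T_x=1+t_x/N$ and $T_x^{-1}=1+\tilde t_x/N$. Both $t_x$ and $\tilde t_x$ are $O(\delta)$, and $\Pi_x\tilde t_x=0$. So $\sum_x(M_x(1-\Pi_x)-N^2a_x)$ consists of terms of types (I) and (II).

By (25), an operator of norm $O(\delta N)$ has size $O(\delta)$ if its range has an excitation within a bounded distance of an end. This applies to $M_\pm-N^2a_\pm$. It also lets us discard $M_x\Pi_x$ for a bounded number of sites $x$ near the ends. Thus, modulo admissible operators,

$$M-M_0=\sum_y[M_y\Omega]_{I_y},\qquad M_y\Omega=Np_y\tau_yv_{-1}^y+u_{y,-1},\qquad\|u_{y,-1}\|\le C\delta.\tag{28}$$

In particular,

$$|\langle g,Mf\rangle|\le C\|g\|_1\bigl(\|f\|_1+\sqrt N\|f\|\bigr).\tag{29}$$

*Step 3: the term $KM$.* Let $K_k$ be the $k$-th term of (23), and let $g$ have degree $n$. Since $\phi_k$ has an excitation at $0$,

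$$\|K_k^*g\|\le C\delta2^{-7k/4}N^{-1}\sum_y\|m_yg\|\le C\delta2^{-7k/4}(n/N)^{1/2}\|g\|.$$

This proves (24).

Next consider $Q_xK_k^*g$. The boxes $y+B_k$ disjoint from $I_x$ give the same bound with $Q_xg$ in place of $g$. The boxes containing $I_x$ give zero. There remain boundedly many boxes. Each contributes only if a site $z$ of $I_x$ outside the box is excited, so it gives at most $C\delta2^{-7k/4}N^{-1}\sum_z\|m_ym_zg\|$. Also $K^*$ commutes with $m_1$ and $m_N$. By (26),

$$\|K^*g\|_1\le C\delta(n/N)^{1/2}\|g\|_1.$$

Together with (29), (25) and $n\le N$, this shows that $KM$ is admissible.

*Step 4: the commutator.* The terms $M_\pm$ commute with $K$. Fix $y$ and $k$, and write $O=[\tau_y\phi_k^y]_{y+B_k}$.

There are boundedly many intervals $I_x$ that straddle an end of $y+B_k$, and they do not meet $[y,y+d_k]$. For these,

$$a_xO=Q_xa_xO(1-\Pi_x),\qquad Oa_x=m_yOa_xQ_x.$$

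So the part $N^2a_x$ of $M_x$ gives terms of type (I) with bounded intervals. The remainder of $M_x$, which is $O(\delta N)$, gives terms of type (III). Both are summable in $k$.

If $I_x\subset y+B_k$, then $OM_x=0$ and $M_xO=[M_x\tau_y\phi_k^y]_{y+B_k}$. Moreover,

$$N^{-1}p_y\sum_{I_x\subset y+B_k}M_x\tau_y\phi_k^y=Np_y\tau_y(A\phi_k)^y+u_{y,k},\qquad\|u_{y,k}\|\le C\delta\,2^k2^{-7k/4}.\tag{30}$$

Here we used that there are $O(2^k)$ such intervals, and that $a(\rho_x)-a(\rho_y)=O(\delta2^k/N)$.

The components of degree at least two of the $u_{y,k}$, $k\ge-1$, are of type (III). Their total size is at most $C\delta\sum_k2^{3k/2}2^{-7k/4}\le C\delta$. We postpone the components of degree one, which occur only for $k\le0$.

*Step 5: the terms of order $N$.* Let $k(y)$ be the largest $k$ occurring with $y$ in (23). We suppress the translation by $y$ and the superscript $y$. By (20), the leading terms of (28) and (30) add up to $Np_y$ times

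$$\sum_{k=-1}^{k(y)-1}[v_k]_{B_k}(1-\Pi_{B_{k+1}})+[v_{k(y)}]_{B_{k(y)}}+\sum_{k=0}^{k(y)}[(1-\tau)h_k]_{B_k}.\tag{31}$$

Since $P_{B_k}v_k=0$, the first sum is of type (I), with total size at most $C\delta\sum_k4^k2^{-9k/4}\le C\delta$. The second term obeys the same bound, by (27), because $k(y)=k$ for only $O(2^k)$ values of $y$.

For the last sum, let $B_k^-$ be $B_k$ without its right end point $e$. Let $\mathsf c$ be the cyclic shift of $B_k$ to the right, and put $O'=[h_k]_{B_k^-}m_e$. Then

$$[(1-\tau)h_k]_{B_k}=[h_k]_{B_k^-}-[\tau h_k]_{1+B_k^-}-(1-\mathsf c)O'-\mathsf cO'(1-\mathsf c^{-1}).$$

The operators $1-\mathsf c^{\pm1}$ are annihilated on both sides by $P_{B_k}$. Also $O'=O'm_e$, and the range of $\mathsf cO'$ is excited at the left end of $B_k$. So the last two terms are of type (I) with $|B'|=1$. Their total size is at most $C\delta\sum_k2^{3k/2}2^{-7k/4}$.

We sum the first two terms by parts in $y$. This gives $\sum_{y,k}[u'_{y,k}]_{y+B_k^-}$, where

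$$u'_{y,k}=N\tau_y\bigl(p_yh_k^y-p_{y-1}h_k^{y-1}\bigr),\qquad\|u'_{y,k}\|\le C\delta2^{-7k/4}.$$

The end terms have an excitation within $O(2^k)$ of an end of the chain. By (25) their size is at most $C\delta2^{k/2}2^{-7k/4}$. The components of $u'_{y,k}$ of degree at least two are of type (III).

*Step 6: degree one.* It remains to treat the degree one part of $u_y=u_{y,-1}+u_{y,0}+u'_{y,0}$. Placing these three vectors in a common box costs a term of type (II). The boundedly many $y$ near the ends for which one of them is missing contribute $O(\delta)$ in operator norm.

Define $\mathfrak m(v)=\sum_z\sqrt{\chi_z}\,v(\{z\})$, which is the expectation of $\sum_z(n_z-\rho_z)$. The bulk terms conserve this quantity, so $\mathfrak m(M_xv)=0$. By (28), (30), (20) and Lemma 2(iii),

$$\mathfrak m(u_{y,-1}+u_{y,0})=-Np_y\,\mathfrak m\bigl(\tau_y(1-\tau)h_0^y\bigr).$$

Consequently,

$$\mathfrak m(u_y)=N\bigl[p_y\,\mathfrak m(\tau_{y+1}h_0^y)-p_{y-1}\,\mathfrak m(\tau_yh_0^{y-1})\bigr]=\bigl(p\sqrt\chi\,\langle\mathbf 1,h_0\rangle\bigr)'_y+O(\delta/N).$$

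The main term is $-(D\bar\rho')'$, which vanishes by (2). Since $\mathfrak m(u_y)=\sqrt{\chi_y}\,\langle\mathbf 1,u_y\rangle+O(\delta/N)$, the remaining operator is of type (IV). ∎

**Corollary.** *There are $\alpha_0,c_1>0$ such that the following holds for small $\delta$ and $0\le\alpha\le\alpha_0$. If $|\arg(\lambda+c_1)|\le\frac\pi2+c_1$, then $\lambda+M$ is invertible on $\Omega^\perp$, and $(\lambda+M)^{-1}g=(1+K)\check f$ with*

$$|\lambda|\,\|e^{\alpha\mathcal N}\check f\|+\|e^{\alpha\mathcal N}\check f\|_1\le C\|e^{\alpha\mathcal N}g\|.\tag{32}$$

*The steady state is unique, and $\Theta W\omega_N=(1+K)(\Omega+\check f)$ with $\|e^{\alpha\mathcal N}\check f\|_1\le C\delta$.*

**Proof.** Conjugate all operators by $e^{\alpha\mathcal N}$. This changes $M_0$ by a form of size $O(\alpha)$. By Proposition 2 and (25), the form $M(1+K)$ is then bounded and coercive for $\|\cdot\|_1$ on $\Omega^\perp$, once $\alpha_0$ and $\delta$ are small. By (24) and $\mathcal N\le N$, we have $\|K\|\le C\delta$. Hence, in a sector of the stated kind,

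$$|\langle f,(\lambda+M)(1+K)f\rangle|\ge c\bigl(|\lambda|\,\|f\|^2+\|f\|_1^2\bigr)\qquad(f\perp\Omega).$$

This proves (32). Since $M_0\Omega=0$, the steady state is found by solving $M(1+K)\check f=-(M(1+K)-M_0)\Omega$, and Proposition 2 bounds the right side. ∎

This establishes the uniqueness and spectral statements of the Theorem.

## 6. The Fluctuations: Derivation of the Onsager–Machlup Process

*Convergence to Fock Space.* Given a vector $f_N$, let $J_Nf_N$ be the element of the symmetric Fock space over $L^2(0,1)$ whose $n$-th component equals $N^{n/2}(n!)^{-1/2}f_N(\{z_1,\dots,z_n\})$ on the cell $\prod_i((z_i-1)/N,z_i/N]$. It is zero if two of the $z_i$ coincide. We write $f_N\to f$ if

$$J_Nf_N\to f\ \text{ in norm},\qquad\|(1-E)f_N\|\to0,\qquad\sup_N\|e^{\alpha\mathcal N}f_N\|<\infty\ \text{ for some }\alpha>0.$$

For continuous real $u$, the operator $b_N(u)=N^{-1/2}\sum u_zb_z$ and its adjoint are bounded by $C(1+\mathcal N)^{1/2}$. They preserve this convergence, and in the limit they become the Fock operators $b(u)$ and $b^*(u)$. The same holds for $e^{b_N(u)}$, by its power series.

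Suppose that $\|e^{\alpha\mathcal N}\check f_N\|_1$ is bounded, with $\alpha>0$. Then $K\check f_N\to0$ by (24). By Rellich's theorem in each degree, $(1+K)\check f_N$ has convergent subsequences. The boundary terms in $\mathcal E$ force the components of any limit to lie in $H_0^1$. It remains to identify the limits, and for this we use the generating function

$$\hat f(G)=\langle\Omega,e^{b(\sqrt\chi G)}f\rangle.$$

We write $\partial_H$ for its derivative in the direction $H$.

**Proposition 3.** *If $f_N\to f$ and $(\lambda+M)f_N\to f^0$, then for all real $G\in C_c^\infty(0,1)$,*

$$\Bigl(\lambda-\tfrac12\int\Phi G^2\Bigr)\hat f(G)-(\partial_{DG''}\hat f)(G)=\hat f^0(G).\tag{33}$$

**Proof.** *Step 1: tilting.* Let $\mu=\ln(\rho/(1-\rho))$ be the chemical potential. Let $\tilde\rho$ be the profile with chemical potential $\mu+\theta$, where $\theta=N^{-1/2}G$. Put $\Lambda_\theta\omega=e^{\theta n/2}\omega e^{\theta n/2}$ and

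$$V=\bigotimes_z(1-\rho_z+\rho_ze^{\theta_z})^{-1}\,\Theta_{\tilde\rho_z}\Lambda_{\theta_z}\Theta_{\rho_z}^{-1}.$$

The $z$-th factor fixes $e_0$, and its other diagonal entries are $1+O(\theta_z)$. Its only off-diagonal term is $(\sqrt{\chi_z}\,\theta_z+O(\theta_z^2))b_z$. Hence $Vf_N\to e^{b(\sqrt\chi G)}f$.

Since $a$ is conservative, the bulk terms of $\tilde M=VMV^{-1}$ are

$$\tilde M_x=N^2\tilde T_x^{-1}a_x(\tilde\rho_x)\tilde T_x,\qquad\tilde T_x=\bigotimes_{z\in I_x}\Theta_{\tilde\rho_x}\Lambda_{\theta_x-\theta_z}\Theta_{\tilde\rho_z}^{-1}=T_x+O(N^{-3/2}).$$

The boundary terms are unchanged. Put $\tilde p=\mu'\sqrt{\chi(\tilde\rho)}$ and $q=G'\sqrt{\chi(\tilde\rho)}$. Direct expansion gives

$$Q_x\tilde T_x\Omega=N^{-1}\tilde p_x\tau_xw+O(N^{-2}),\qquad Q_x(\tilde T_x^{-1})^*\Omega=N^{-3/2}q_x\tau_xw+O(N^{-5/2}).\tag{34}$$

We apply Lemma 2 to $a^*$, and the superscript $y$ now means evaluation at $\tilde\rho_y$. Choose $k_N$ with $2^{k_N}\asymp N^{2/3}$, and take the test vector

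$$g=\Omega+N^{-3/2}\sum_y\sum_{k=0}^{k_N}q_y\tau_y\phi_k^{*y}.$$

Then $\|g-\Omega\|\to0$, and $M_\pm^*g=0$ for large $N$. We shall show that $\tilde M^*g$ is bounded and that, weakly,

$$J_N\tilde M^*g\rightharpoonup-\tfrac12\Bigl(\int\Phi G^2\Bigr)\Omega-b^*(\sqrt\chi\,DG'')\Omega.\tag{35}$$

Eq. (33) then follows by passing to the limit in $\langle g,(\lambda+\tilde M)Vf_N\rangle=\langle g,V(\lambda+M)f_N\rangle$.

*Step 2: boundedness, and the higher degrees.* In this step we omit the vacuum component of $\tilde M^*g$. Vectors orthogonal to $\Omega$ with disjoint supports are orthogonal. So a sum over $y$ of such unit vectors, supported in $y+B_k$, has norm $O((N2^k)^{1/2})$.

By (34), $\tilde M_y^*\Omega=N^{1/2}q_y\tau_ya^*w+O(N^{-1/2})$. To these terms we add those in which $\tilde M_x^*$ acts on $\tau_y\phi_k^{*y}$ with $I_x\subset y+B_k$. We expand as in (30), use (20), and sum by parts. The result is

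$$N^{1/2}\sum_yq_y\tau_yv_{k_N}^{*y}+N^{-1/2}\sum_{y,k}\tilde u_{y,k},$$

where $\tilde u_{y,k}$ is supported in $y+B_k$ and has norm $O(2^{-3k/4})$. The first sum has norm $O(N2^{-7k_N/4})$, which tends to zero. The $k$-th term of the second has norm $O(2^{-k/4})$.

In the remaining terms $I_x$ does not meet the support of $\tau_y\phi_k^{*y}$. They are therefore the products $N^{-3/2}q_y\,(\tilde M_x^*\Omega)\otimes\tau_y\phi_k^{*y}$. The vacuum component of $\tilde M_x^*\Omega$ is $O(N^{-1/2})$, and its total contribution is $O(N^{-1/2})$. The rest gives, for each $k$, at most $N^2$ vectors of norm $O(N^{-1}2^{-7k/4})$. Each of these is orthogonal to all but $O(4^k)$ of the others, so their sum has norm $O(2^{-3k/4})$.

These bounds are summable in $k$, uniformly in $N$. For fixed $k$, every configuration of degree at least two that occurs has two excitations within a bounded distance. Under $J_N$ such configurations occupy sets of vanishing measure. So the components of degree at least two tend weakly to zero.

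*Step 3: degree zero.* We have

$$\langle g,\tilde M\Omega\rangle=N^2\sum_x\bigl\langle Q_x(\tilde T_x^{-1})^*g,\ a_xQ_x\tilde T_x\Omega\bigr\rangle.$$

Only configurations supported in $I_x$ contribute to the $x$-th term. On these, the left vector is $N^{-3/2}q_x\tau_x(w+\psi^*)+O(N^{-5/2})$. By (34) and (14),

$$\langle g,\tilde M\Omega\rangle=N^{1/2}\int G'\mu'\sigma(\tilde\rho)+O(N^{-1/2}).$$

Now $\mu'\sigma(\bar\rho)=D\bar\rho'$ is constant, so the term of order $N^{1/2}$ vanishes. The limit is $\int GG'\sigma'=-\frac12\int\Phi G^2$.

*Step 4: degree one.* Let $u$ be smooth and real, and put $v=\sqrt\chi\,u$. We repeat Step 3 with $b_N^*(u)\Omega$ in place of $\Omega$. By (22) and (8),

$$N^{3/2}Q_x\tilde T_xb_N^*(u)\Omega=\chi_x^{-1/2}v'_x\,\tau_xw+p_x\sum_zu_zb_z^*\tau_xw+o(1).$$

The error is uniform over configurations, and only those with at most one excitation $z$ outside $I_x$ occur. On such configurations, $N^{3/2}Q_x(\tilde T_x^{-1})^*g-q_x\tau_x(w+\psi^*)$ tends pointwise to zero. By (15), both terms of this difference are $O(|z-x|^{-7/4})$ when $z$ is present. Dominated convergence and Lemma 3 give

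$$\langle g,\tilde Mb_N^*(u)\Omega\rangle\to\int G'\bigl(Dv'+\bar\rho'u\,\langle j^*,b^*w\rangle\bigr)=\int G'(Dv)'=-\int DG''v.$$

This proves (35). ∎

**Proof of Part (a).** For a Fock vector $f$, define $Y_f$ by $\hat f(G)=e^{\Gamma(G,G)/2}Y_f(G)$. By (4), $2\Gamma(DG'',G)=-\int\Phi G^2$. So (33) becomes

$$(\lambda-\partial_{DG''})Y_f=Y_{f^0}.$$

Expand in powers of $G$ and polarise. The $n$-th kernels then satisfy $(\lambda-\sum_i\mathcal L_i)Y_f^{(n)}=Y_{f^0}^{(n)}$ in the sense of distributions. If the components of $f$ are in $H_0^1$, so are these kernels. For $\lambda\ge0$ and $n\ge1$, the equation therefore determines them uniquely.

By the Corollary and compactness, the steady state vectors thus converge:

$$f_N^{\rm st}:=\Theta W\omega_N\to f^{\rm st},\qquad\hat f^{\rm st}(G)=e^{\Gamma(G,G)/2}.\tag{36}$$

In the same way, if $f_N^0\to f^0$ and $f_N^0\perp\Omega$, then $(\lambda+M)^{-1}f_N^0$ converges for $\lambda>0$. By (32) and Vitali's theorem, it converges throughout the open sector. The Cauchy integral for the semigroup then shows that $e^{-tM}f_N^0$ converges to a vector $f^t$, which is bounded and continuous in $t>0$. Comparison of Laplace transforms gives

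$$Y_{f^t}(G)=Y_{f^0}(G^t).\tag{37}$$

The restriction $f_N^0\perp\Omega$ is removed by subtracting a multiple of $f_N^{\rm st}$.

Next we consider the field. Since $Z_x$ is conservative, its commutator with $\Xi(H)$ is a local operator of norm $O(N^{-3/2})$. So conjugation by $W$ changes $\Xi(H)$ by a sum of $O(N)$ such operators, which is negligible. From the definition of the frames,

$$\Theta\,\Xi(H)\,\Theta^{-1}=b_N(\sqrt\chi H)+b_N^*(\sqrt\chi H)+O(N^{-1/2}\mathcal N),$$

with a diagonal remainder. This holds for left and for right multiplication.

Finally, put $\mathcal Z_f(G)=e^{\int\chi G^2/2}\hat f(G)=e^{\Sigma(G)/2}Y_f(G)$. In the limit, the operations on the left of (6) act on $\mathcal Z$ as follows.

- The initial function is $e^{\Sigma(G)/2}$, by (36).
- The field $\Xi(H)$ acts as $\partial_H$.
- The semigroup sends $\mathcal Z(G)$ to $\mathcal Z(G^t)\,e^{(\Sigma(G)-\Sigma(G^t))/2}$, by (37).
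- The trace is evaluation at $G=0$.

By (5), the same rules generate $\mathbf E[\xi_{t_1}(G^{(1)})\cdots\xi_{t_k}(G^{(k)})e^{\xi_t(G)}]$ for $t\ge t_k$. This proves (6). ∎

## 7. Long Range Spatial Correlations and Entropy

**Proof of Part (b).** Since $EW=E$, we have, for every classical configuration $s$,

$$f_N^{\rm st}(s)=\Bigl\langle\prod_{z\in s}\frac{n_z-\rho_z}{\sqrt{\chi_z}}\Bigr\rangle.\tag{38}$$

The asserted convergence therefore follows from the components of degree one and two of (36).

Suppose that $\rho_+\ne\rho_-$ and $\Gamma=0$. Then $\Phi=0$ by (4), so $\sigma(\bar\rho)$ is an affine function of position. By (2), so is $\mathsf D(\bar\rho)$, where $\mathsf D(\rho)=\int_0^\rho D$, and the latter is not constant. Hence $\sigma=c'+c''\mathsf D$ between $\rho_-$ and $\rho_+$, for some constants $c',c''$.

By analyticity this identity holds on all of $(0,1)$. Since $D$ is bounded, $\sigma=D\chi$ tends to zero at both ends of that interval. This forces $c'=c''=0$, which contradicts $\sigma>0$. ∎

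**Proof of Part (c).** We write $S(\cdot|\cdot)$ for the relative entropy, and first show that the off-diagonal part of $\omega=\omega_N$ does not contribute.

The support of a steady state is invariant under the jump operators and the effective non-Hermitian Hamiltonian. It is thus spanned by occupation number states and closed under boundary flips and, by (A), under nearest neighbour hops. So $\omega$ is faithful.

Spohn's inequality [18] states that $\operatorname{tr}(\mathcal R\omega)(\ln\omega-\ln\nu)\le0$ for a Lindblad generator $\mathcal R$ with a faithful stationary state $\nu$. We apply it to the two reservoir terms in the identity $\operatorname{tr}(\mathbb L\omega)\ln\omega=0$. This gives

$$\gamma\sum_z\bigl[S(\omega|E_z\omega)+S(E_z\omega|\omega)\bigr]\le C\bigl(|\langle n_1\rangle-\rho_-|+|\langle n_N\rangle-\rho_+|\bigr).$$

The right side tends to zero, because the degree one part of $f_N^{\rm st}$ does. Dephasing one site at a time, and using the monotonicity of relative entropy, we obtain

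$$0\le S(E\omega)-S(\omega)\le\sum_zS(\omega|E_z\omega)\to0.$$

Now let $\nu=\otimes_z\nu_{\rho_z}$. By (38), the density of the classical state $E\omega$ with respect to $\nu$ is

$$U_N=\sum_{s\ \rm classical}f_N^{\rm st}(s)\prod_{z\in s}\frac{n_z-\rho_z}{\sqrt{\chi_z}}.$$

Approximate $f^{\rm st}$ in norm by finite sums of tensor products of indicators of disjoint intervals. The corresponding lattice functions are polynomials in block sums, to which the central limit theorem applies. By (36), $U_N$ therefore converges in law under $\nu$ to the white noise functional $U$ whose Wiener–Itô expansion is $f^{\rm st}$. The second moments are bounded, so $S(E\omega|\nu)\to\mathbf E\,U\ln U$.

By (36), the Laplace transform of $U$ identifies it as the density, with respect to white noise, of the centred Gaussian measure with covariance $1+\chi^{-1/2}\Gamma\chi^{-1/2}$. If $1+\lambda_i$ are the eigenvalues of this operator, then

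$$\mathbf E\,U\ln U=\tfrac12\sum_i\bigl(\lambda_i-\ln(1+\lambda_i)\bigr),$$

which is minus the right side of (7). Finally,

$$S(E\omega|\nu)=\sum_z\mathsf s(\langle n_z\rangle)-S(E\omega)+\sum_zS(\nu_{\langle n_z\rangle}|\nu_{\rho_z}).$$

The last sum is at most $\sum_z|f_N^{\rm st}(\{z\})|^2$, which tends to zero. ∎

## 8. Concluding Remarks

For the chains treated here, the macrostatistical picture of Ref. [16] follows from the microscopic equation of motion. The classical character of the fluctuations, the regression law and the strength of the noise are all derived, without integrability, weak coupling or a gradient condition. The convergence (36) also controls the whole steady state, which is why it determines the entropy to order one.

The result has three limitations. First, $\delta$ must be below a threshold, although one that is independent of $N$. Our norm requires the limiting Gaussian density to be square integrable, and this need not be so under strong driving. Secondly, the estimates are specific to one dimension and to one conserved quantity, whereas Ref. [16] allows any number of each. Thirdly, the bulk dephasing is essential to Lemma 1, so the corresponding theorem for a purely Hamiltonian interacting bulk is not reached.
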